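\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}

\title{Strong factorization in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $\phi:X\dashrightarrow Y$ is a birational map of nonsingular complex projective varieties. The problem of strong factorization asks for a commutative diagram
\begin{equation}\label{diagram}
\begin{array}{rcl}
X_1&\stackrel{\psi}{\dashrightarrow}&Y_1\\
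\Phi\downarrow&&\downarrow\Psi\\
X&\stackrel{\phi}{\dashrightarrow}&Y
\end{array}
\end{equation}
in which $\Phi$ and $\Psi$ are products of blow ups of nonsingular subvarieties and $\psi$ is an isomorphism. The question goes back to Hironaka, and is Conjecture 0.2.1 of \cite{AKMW}. Its toric case, with orbit closures as centers, is Oda's conjecture. Toroidalization was proposed in \cite{AKMW} as a way of reducing the first problem to the second.

For surfaces the answer is classical. If blow ups and blow downs may come in any order, a factorization exists in every dimension (\cite{AKMW}, \cite{W3}). Strong factorization holds locally along a valuation (\cite{C1}, \cite{Ka}), and it holds for toric varieties if weighted blow ups are allowed \cite{AP}. Cutkosky proved toroidalization for morphisms from 3-folds (\cite{C2}, \cite{C3}, \cite{C4}). Tschinkel and Zhang \cite{TZ} have recently proved Oda's conjecture in dimension 3, and with it strong factorization for 3-folds. In higher dimensions the problem is open, even for toric varieties.

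In this paper we construct the diagram (\ref{diagram}) in every dimension, with $\psi$ an isomorphism in codimension one.

\begin{Theorem}\label{main}
Suppose that $\phi:X\dashrightarrow Y$ is a birational map of nonsingular complex projective varieties. Then there exists a commutative diagram (\ref{diagram}) such that
\begin{enumerate}
\item[1.] $\Phi$ and $\Psi$ are products of blow ups of nonsingular subvarieties,
\item[2.] $\psi$ is an isomorphism in codimension one, and
\item[3.] $\psi$ is a product of flips between projective ${\bf Q}$-factorial varieties with terminal singularities.
\end{enumerate}
More generally, any finite set of nonsingular projective models of a function field over ${\bf C}$ can be blown up along sequences of nonsingular subvarieties so that 2 and 3 hold for every two of the resulting models.
\end{Theorem}

By a flip we mean the flip of a small extremal contraction, with no condition on the sign of the canonical class.

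Thus a birational map is a sequence of ordinary blow ups, followed by flips, followed by ordinary blow downs. Every divisor is extracted before any divisor is contracted. The varieties $X_1$ and $Y_1$ have the same prime divisors, and so the same Picard group, effective cone, movable cone and section rings. Strong factorization is reduced to the case of maps which are isomorphisms in codimension one.

We do not prove the strong factorization conjecture itself. The map $\psi$ which we construct need not be an isomorphism. Proposition \ref{nosync} shows that, for a general choice of height, the subdivision process which matches the divisors does not match the cones, however long it is continued.

We deduce Theorem \ref{main} from the following form of toroidalization. The terms are defined in Section \ref{SectionNotation}.

\begin{Theorem}\label{tor}
Suppose that $f:X\rightarrow Y$ is a dominant morphism of nonsingular complex projective varieties with simple normal crossings divisors $D_X$ and $D_Y$, such that $f^{-1}(D_Y)\subset D_X$. Then there exist chains of blow ups of possible centers $X_1\rightarrow X$ and $Y_1\rightarrow Y$ such that $f$ induces a log smooth morphism of pairs $X_1\rightarrow Y_1$. The chain on $X$ can be taken to be invariant under all vector fields in the kernel of $df$.
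\end{Theorem}

This is not strong toroidalization in the sense of \cite{C4}, since our centers need not lie over the given divisors. The published results in arbitrary dimension allow general modifications or stacks (\cite{AK}, \cite{ADK}, \cite{ATW}), are local (\cite{C1}, \cite{BB}), or assume that $f$ is locally toroidal \cite{Ah}. None of them suffices for Theorem \ref{main}, so we include a complete proof of Theorem \ref{tor}.

The proof rests on principalization of ideals by ordinary blow ups compatible with a foliation (Theorem \ref{fol}). Belotto da Silva \cite{B} introduced this problem and the appropriate centers, and solved it for invariant ideals and for foliations by curves. It is solved with weighted blow ups in \cite{ABTW}, from which we take the device of applying it to a graph. Our induction uses the homogenized ideal of W{\l}odarczyk \cite{W1}, and we glue local constructions as in \cite{Ko}. The passage from Theorem \ref{tor} to Theorem \ref{main} adapts the Farey nets of \cite{M} and \cite{G} to the divisors of log discrepancy zero. The flips are found by the method of \cite{Kw}.

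\section{Notation}\label{SectionNotation}

Varieties are irreducible and defined over ${\bf C}$. Since we will integrate vector fields, sheaves are taken in the analytic topology. On a projective variety, all coherent sheaves and closed submanifolds are algebraic. The zero set of an ideal sheaf $\cI$ is written $V(\cI)$.

A {\it pair} is a complex manifold $X$ with a simple normal crossings (SNC) divisor $D_X$. The divisor is given as an ordered list of nonsingular, possibly disconnected hypersurfaces, in which empty members are ignored. We write $T_X$ for the locally free sheaf of vector fields tangent to $D_X$, and $\Omega_X$ for its dual. A {\it vector field} always means a local section of $T_X$, and its value at a point is taken in the fiber of this bundle. A {\it monomial} is a local holomorphic function $\mu$ whose zeros lie in $D_X$. Then $d\mu/\mu$ is a section of $\Omega_X$.

A {\it morphism of pairs} is a morphism $f:X\rightarrow Y$ with $f^{-1}(D_Y)\subset D_X$. It induces $df:T_X\rightarrow f^*T_Y$, and it is {\it log smooth} if $df$ is surjective. Toroidal morphisms of pairs are log smooth.

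A {\it possible center} is a closed submanifold $Z$ of $X$ such that, in suitable coordinates at each point, $Z$ and the members of $D_X$ are coordinate subspaces. Let $\pi:X'\rightarrow X$ be its blow up. The divisor $D_{X'}$ consists of the strict transform of $D_X$ followed by the exceptional divisor. We allow components of $Z$ of codimension one, which are only added to the divisor, and of codimension zero, which are deleted. Let $e$ be a local equation of the exceptional divisor. The usual charts show that
\begin{equation}\label{charts}
e\,\pi^*T_X\subset T_{X'}\subset \pi^*T_X.
\end{equation}
They also show that the vector fields tangent to $Z$ lift to $X'$, and that these lifts generate $T_{X'}$.

A {\it chain} is a finite sequence of blow ups of possible centers. It is {\it invariant} under a vector field $\xi$ if $\xi$ is tangent to the first center, the lift of $\xi$ is tangent to the second, and so on. By (\ref{charts}), vector fields which are independent at $p$ have lifts which are independent at all points above $p$. In particular, if a chain $\pi:X'\rightarrow X$ is invariant under a subbundle $\cG$ of $T_X$, then $\pi^*\cG$ is a subbundle of $T_{X'}$.

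If $Z\subset V(\cI)$, the {\it transform} of $\cI$ under the blow up of $Z$ is $e^{-1}\cI\cO_{X'}$. A chain is {\it admissible} for $\cI$ if each center lies in the zero set of the current transform. It {\it resolves} $\cI$ if, in addition, the last transform is the unit ideal. Suppose that $\cI\subset\cJ$ and that a chain resolves $\cJ$. Then $\cJ\cO_{X'}$ is locally generated by a monomial $\mu$, the chain is admissible for $\cI$, and the transform of $\cI$ is $\mu^{-1}\cI\cO_{X'}$.

Suppose that $\cA$ is a sheaf of vector fields. We write $\cA(\cI)$ for the ideal generated by $\cI$ and all $\xi(u)$ with $\xi\in\cA$ and $u\in\cI$. The iterates of this operation are written $\cA^k(\cI)$. We say that $\cA$ {\it preserves} $\cI$ if $\cA(\cI)=\cI$. If $\mu$ is a monomial then $\xi(\mu)/\mu$ is holomorphic. Hence for an $\cA$-invariant chain and a monomial $\mu$ dividing $\cI\cO_{X'}$, the Leibniz rule gives
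\begin{equation}\label{leibniz}
\cA^k(\mu^{-1}\cI\cO_{X'})=\mu^{-1}\cA^k(\cI)\cO_{X'}.
\end{equation}

\section{Canonical chains}

As is usual in the analytic theory of resolution, a manifold is regarded as a germ along a compact subset. For a projective variety this subset is the whole variety. A center is empty if it misses the preimage of the compact set. A local isomorphism must take the compact set of its source into that of its target.

\begin{Definition}\label{canonical}
A {\it datum} is a pair $X$ together with a coherent ideal sheaf, and possibly a subbundle of $T_X$. Consider a rule which assigns a chain without empty centers to each datum of some class. The rule is {\it canonical} if, for every local isomorphism $X^{\#}\rightarrow X$, the chain of the pulled back datum is the pull back of the chain of $X$, with the empty centers deleted.
\end{Definition}

Our classes will be closed under pull back, finite disjoint union, and small enlargement of the compact set. We use Hironaka's theorem in the following form, which is the canonical resolution of the marked ideal $(\cI,1)$. Any components on which $\cI$ vanishes identically are taken as the first center.

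\begin{Theorem}[\cite{BM}, \cite{W2}]\label{standard}
There is a canonical rule which assigns to every pair $X$ and coherent ideal sheaf $\cI$ a chain resolving $\cI$.
\end{Theorem}

We call this chain the {\it standard resolution} of $\cI$.

\begin{Lemma}\label{flows}
Suppose that a chain on $X$ is given by a canonical rule.
\begin{enumerate}
\item[1.] If two local isomorphisms $a,b:V\rightarrow X$ induce the same datum on $V$, then the two pulled back chains agree term by term, empty centers included.
\item[2.] If the flow of a vector field $\xi$ preserves the datum, then the chain is invariant under $\xi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For 1, apply Definition \ref{canonical} to the two maps $X\sqcup V\rightarrow X$ which are the identity on $X$, and $a$ or $b$ on $V$. In neither case is a center deleted. For 2, enlarge the compact set. Apply 1 to the inclusion of a small compact neighborhood of a point and to its composition with the flow of $\xi$ for a small time.
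\end{proof}

The flow of $\xi$ preserves an ideal $\cI$ if $\xi(\cI)\subset\cI$, and it preserves a subbundle $\cF$ if $[\xi,\cF]\subset\cF$.

Suppose that $f:X\rightarrow Y$ is a dominant morphism of projective pairs, and that a chain $Y'\rightarrow Y$ is given. For each center $C$ in turn, apply the standard resolution to the pull back of $\cI_C$ to the current model of $X$. We obtain a chain $X'\rightarrow X$ and a morphism of pairs $X'\rightarrow Y'$. We call this the {\it induced chain}.

\begin{Lemma}\label{induced}
Suppose that $Y'\rightarrow Y$ is invariant under a sheaf of vector fields $\cA$, and that $\cB\subset T_X$ satisfies $df(\cB)\subset\cO_X\cA$. Then the induced chain is $\cB$-invariant.
\end{Lemma}

\begin{proof}
Let $\xi\in\cB$, and write $df(\xi)=\sum a_i\eta_i$ with $\eta_i\in\cA$. Then $\xi(f^*u)=\sum a_if^*(\eta_iu)$, so $\xi$ preserves $\cI_C\cO_X$ for the first center $C$. By Lemma \ref{flows}, $\xi$ lifts through the standard resolution of this ideal. The relation $df(\xi)=\sum a_i\eta_i$ holds for the lifts, since it holds on a dense open set. We can thus proceed to the next center.
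\end{proof}

\begin{Lemma}\label{lifting}
Suppose that $g:Y\rightarrow S$ is a log smooth morphism of projective pairs, that $S'\rightarrow S$ is the blow up of a possible center $C\ne S$, and that $Y'\rightarrow Y$ is the induced chain.
\begin{enumerate}
\item[1.] The chain is invariant under $\ker dg$, and $Y'\rightarrow S'$ is log smooth.
\item[2.] Suppose that $f:X\rightarrow Y$ is a dominant morphism of projective pairs such that $gf$ factors through a morphism of pairs $X\rightarrow S'$. Then the chain on $X$ induced by $Y'\rightarrow Y$ is $T_X$-invariant.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cA_S$ be the sheaf of vector fields tangent to $C$, and let $\cA\subset T_Y$ be the preimage of $\cO_Y\cA_S$ under $dg$. The sheaf $\cA$ contains $\ker dg$, and the chain $Y'\rightarrow Y$ is $\cA$-invariant by Lemma \ref{induced}. Every germ in $\cA_S$ is the image of a germ in $\cA$, and the lifts of $\cA_S$ generate $T_{S'}$. This proves 1.

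In the situation of 2, $d(gf)$ factors through the pull back of $T_{S'}$, so its image lies in $\cO_X\cA_S$. The pull back to $X$ of the exact sequence of bundles
$$
0\rightarrow\ker dg\rightarrow T_Y\rightarrow g^*T_S\rightarrow 0
$$
then shows that $df(T_X)\subset\cO_X\cA$. Now apply Lemma \ref{induced}.
\end{proof}

\section{Foliations and aligned centers}

A {\it foliation} on a pair $X$ is a subbundle $\cF$ of $T_X$ which is closed under the Lie bracket. A hypersurface $H$ is {\it transversal} to $\cF$ if at each point of $H$ there are a local equation $x$ of $H$ and $\partial\in\cF$ with $\partial x=1$. The flow of $\partial$ preserves $D_X$ and $\cF$. It identifies $X$ locally with the product of the pair $H$ and a disc $\Delta$, and identifies $\cF$ with the sum of $T_\Delta$ and a foliation $\cF_H$ on $H$. The sections of $\cF_H$ are the restrictions of the sections of $\cF$ tangent to $H$.

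\begin{Definition}\label{aligned}
A possible center $Z$ is {\it aligned} with $\cF$ if near each of its points there is a decomposition
$$
X=X_0\times\Delta^k,\quad D_X=D_{X_0}\times\Delta^k,\quad \cF=\cF_0\oplus T_{\Delta^k},\quad Z=Z_0\times\{0\},
$$
where $\cF_0$ is a foliation on $X_0$ which is tangent to $Z_0$.
\end{Definition}

\begin{Lemma}\label{transform}
Suppose that $\pi:X'\rightarrow X$ is the blow up of $Z$.
\begin{enumerate}
\item[1.] If $Z$ is aligned, then $\cF$ extends from the complement of the exceptional divisor to a unique foliation $\cF'$ on $X'$. It is locally generated by the lifts of $\cF_0$ and the fields $e\,\partial/\partial x_i$, where $x_1,\ldots,x_k$ are the coordinates of $\Delta^k$.
\item[2.] Suppose that $H$ is transversal to $\cF$, and that $Z\subset H$ is aligned with $\cF_H$. Then $Z$ is aligned with $\cF$, the strict transform $H'$ is transversal to $\cF'$, and $\cF'_{H'}=(\cF_H)'$.
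\end{enumerate}
\end{Lemma}

\begin{proof}
The fields listed in 1 are sections of $T_{X'}$, and we must show that they are independent at a point of the exceptional divisor. In the fiber of $\pi^*T_X$ the fields $e\,\partial/\partial x_i$ vanish, and a basis of $\cF_0$ stays independent. So a linear relation can only involve the $e\,\partial/\partial x_i$. These are dual to the forms
$$
dx_j/e=d(x_j/e)+(x_j/e)\,de/e,
$$
which are sections of $\Omega_{X'}$. This proves 1.

The first assertion of 2 follows from the local decomposition $X=H\times\Delta$. At a point of $H'$ we may take $e$ to be a function on $H$. Then $x/e$ is an equation of $H'$, and $e\partial(x/e)=1$. Finally, $\cF'_{H'}$ and $(\cF_H)'$ are subbundles which agree on a dense open set.
\end{proof}

\begin{Theorem}\label{fol}
There is a canonical rule which assigns to every pair $X$, foliation $\cF$ and coherent ideal sheaf $\cI$ a chain of aligned centers resolving $\cI$. This chain is invariant under all sections of $\cF$ which preserve $\cI$.
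\end{Theorem}

\begin{proof}
For $p\in X$, let $S_p$ be the space of values at $p$ of the germs of sections of $\cF$ which preserve $\cI$. Let $\delta(p)$ be the codimension of $S_p$ in the fiber of $\cF$. This function is upper semicontinuous. Let $\delta$ be its maximum on the compact set. We define the rule by induction on $\delta$, using the same recipe at each level.

Every stage of the recipe will be canonical. By Lemma \ref{flows}, it is then invariant under the sections of $\cF$ which preserve $\cI$. Their lifts preserve the transform of $\cI$, and independent sections have independent lifts. Hence $\delta$ does not increase when we replace the datum by its transform. We do this after Steps 1 and 3 without changing notation.

\medskip
\noindent{\bf Step 1.}
The ideals $\cF^k(\cI)$ increase with $k$, so there is a $d$ such that $\cF$ preserves $\cF^d(\cI)$ along the compact set. Apply the standard resolution of $\cF^d(\cI)$. It is $\cF$-invariant, so its centers are aligned, and it is admissible for $\cI$. By (\ref{leibniz}), we now have
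\begin{equation}\label{order}
\cF^d(\cI)=\cO_X.
\end{equation}
If $\delta=0$, then $\cF$ preserved $\cI$ from the start, by Nakayama's lemma, and $\cI$ has been resolved.

Suppose that $\delta>0$. Steps 2 and 3 will replace $d$ by $d-1$ in (\ref{order}), and will do nothing where $\cF^{d-1}(\cI)$ is already the unit ideal. Applying them for $d,d-1,\ldots,1$ therefore resolves $\cI$. The result does not depend on the initial choice of $d$, and it is canonical if each step is.

\medskip
\noindent{\bf Step 2.}
Let $\cJ=\cF^{d-1}(\cI)$ and $\cD=\cJ\cF$. The sheaf of vector fields $\cD$ preserves $\cJ$. We will resolve $\cJ$.

Let $p\in V(\cJ)$. Since $\cF(\cJ)=\cO_X$, there are germs $x\in\cJ$ and $\partial\in\cF$ with $\partial x=1$. Let $H$ be the transversal hypersurface $x=0$. Suppose that $\xi\in\cF$ preserves $\cI$. Then it preserves $\cJ$, so $\xi(x)\in\cJ$. The field $\xi-\xi(x)\partial$ is tangent to $H$, preserves $\cJ$, and has the same value at $p$ as $\xi$. The rank of $\cF_H$ is one less than the rank of $\cF$. Hence the datum $(H,\cF_H,\cJ\cO_H)$ has invariant at most $\delta-1$.

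Cover the part of $V(\cJ)$ in the compact set by finitely many compact pieces, on each of which such an $H$ exists. Apply the rule, by induction, to the disjoint union of these hypersurfaces. By Lemma \ref{transform}, its centers are also the centers of a chain of aligned blow ups of $X$ near each piece. The transforms $\cJ_i$ of $\cJ$ contain the equations of the strict transforms $H_i$ of $H$, and they restrict to the transforms of $\cJ\cO_H$. Thus each local chain resolves $\cJ$.

By (\ref{charts}) and induction on $i$, every section of $\cD$ lifts to a section of $\cJ_iT_{X_i}$ on the $i$-th model $X_i$. It therefore vanishes on the next center. So each local chain is $\cD$-invariant.

We now show that the local chains agree on overlaps. Suppose that $x,x'\in\cJ$ define transversal hypersurfaces $H$ and $H'$ at $p\in V(\cJ)$. After multiplying $x'$ by a constant, we can find $\partial\in\cF$ such that $\partial x$ and $\partial x'$ both have the value 1 at $p$. For $0\le t\le 1$, set
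$$
x_t=x+t(x'-x),\qquad \xi_t=-\frac{x'-x}{\partial x_t}\,\partial\in\cD.
$$
The time dependent field $\xi_t$ vanishes at $p$, so its flow $\varphi_t$ is defined near $p$ up to time 1. This flow fixes $p$, preserves $D_X$, $\cF$ and $\cJ$, and satisfies $x_t\circ\varphi_t=x$. Thus $\varphi_1$ takes the datum on $H$ to the datum on $H'$. By Lemma \ref{flows}, it takes the chain defined by $H$ to the chain defined by $H'$, term by term. But the first chain is $\cD$-invariant, so $\varphi_1$ takes it to itself. Hence the two chains agree near $p$.

The local chains thus glue to a chain $\pi:X'\rightarrow X$ which resolves $\cJ$. The same comparison, applied to the union of two covers, shows that this chain is independent of the cover and is canonical.

\medskip
\noindent{\bf Step 3.}
On $X$, set $\cI_k=\sum_{i=0}^k\cJ^i\cF^i(\cI)$. For $j\in\cJ$, $\xi\in\cF$, $a\in\cJ^i$ and $u\in\cF^i(\cI)$ we have
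$$
j\xi(au)=ja\,\xi(u)+j\xi(a)\,u,\qquad j\xi(a)\in\cJ^i.
$$
This shows that $\cD(\cI_k)=\cI_{k+1}$. Further, $\cJ^d\cF^d(\cI)=\cJ^d=\cJ^{d-1}\cF^{d-1}(\cI)$, so $\cI_d=\cI_{d-1}$. Thus the ideal
$$
\widetilde\cI=\cI_{d-1}=\cD^{d-1}(\cI)
$$
is preserved by $\cD$. It is also preserved by every section of $\cF$ which preserves $\cI$. We have $\cI\subset\widetilde\cI\subset\cJ$, and $\widetilde\cI$ is the unit ideal outside $V(\cJ)$.

Let $\widetilde\cI'$ be the transform of $\widetilde\cI$ on $X'$. We claim that $(X',\cF',\widetilde\cI')$ has invariant at most $\delta-1$. It is enough to check this at a point $p'$ above a point $p\in V(\cJ)$. Let $\mu$ be a monomial generating $\cJ\cO_{X'}$ at $p'$, and take $x$ and $\partial$ as in Step 2.

The field $\mu\partial$ is a linear combination of lifts of sections of $\cD$. So it is a section of $\cF'$ which preserves $\widetilde\cI'$. It is not zero at $p'$, since it takes the value 1 on the section
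$$
dx/\mu=d(x/\mu)+(x/\mu)\,d\mu/\mu
$$
of $\Omega_{X'}$. Its image in $\pi^*T_X$ vanishes at $p'$, since $\mu(p')=0$. On the other hand, take sections of $\cF$ which preserve $\cI$ and whose values are a basis of $S_p$. Their lifts preserve $\widetilde\cI'$, and have independent images in $\pi^*T_X$ at $p'$. We have found $\dim S_p+1$ independent sections of $\cF'$ preserving $\widetilde\cI'$, which proves the claim.

By induction, the rule gives a chain of aligned centers $X''\rightarrow X'$ which resolves $\widetilde\cI'$. It is invariant under the lifts of $\cD$, so these lift to sections of $\cF''$. The composite chain $X''\rightarrow X$ resolves $\widetilde\cI$, and so is admissible for $\cI$. Let $\nu$ be a local monomial generator of $\widetilde\cI\cO_{X''}$. By (\ref{leibniz}),
$$
(\cF'')^{d-1}(\nu^{-1}\cI\cO_{X''})\supset\nu^{-1}\cD^{d-1}(\cI)\cO_{X''}=\cO_{X''}.
$$
This is (\ref{order}) for the transform of $\cI$, with $d-1$ in place of $d$.
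\end{proof}

\section{Prepared morphisms}\label{SectionPrepared}

We prove Theorem \ref{tor} by induction on $m=\dim Y$. There is nothing to prove if $m=0$. In this section and the next we assume that $m>0$, and that the theorem holds for targets of dimension $m-1$.

Choose a transcendence basis $s_1,\ldots,s_{m-1},w$ of ${\bf C}(Y)$. After resolving base ideals on $Y$ and taking the induced chain on $X$, these functions define morphisms
$$
g:Y\rightarrow S={\bf P}^{m-1},\qquad w:Y\rightarrow{\bf P}^1.
$$
We give $S$ the empty divisor. On whichever models of $X$ and $Y$ are under consideration, set
$$
\cG=\ker df,\qquad \cF=\ker d(gf),\qquad \cL=\ker dg.
$$
These are the sheaves of vector fields which annihilate ${\bf C}(Y)$ in the first case, and ${\bf C}(S)$ in the other two. They are saturated and closed under the bracket. The sheaf $\cL$ has rank one, and $\cG$ has corank one in $\cF$.

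A {\it permitted modification} of $f$ consists of a chain on $Y$ and a $\cG$-invariant chain on $X$, such that $f$ lifts to a morphism of pairs. A composition of permitted modifications is permitted. By Lemma \ref{induced}, any chain on $Y$ together with its induced chain is permitted. We must make $f$ log smooth by a permitted modification.

If $\cG$, $\cF$ and $\cL$ are subbundles, then $df$ induces a nonzero homomorphism of line bundles
$$
\cF/\cG\rightarrow f^*\cL.
$$
Let $R$ be its divisor of zeros.

\begin{Definition}\label{prepared}
The morphism $f$ is {\it prepared} if $\cG$, $\cF$ and $\cL$ are subbundles and $R$ is supported on $D_X$.
\end{Definition}

\begin{Lemma}\label{prepare}
After a permitted modification, $f$ is prepared.
\end{Lemma}

\begin{proof}
Apply the induction hypothesis to $g$, and take the induced chain on $X$. Then $\cL$ is a subbundle, since it is the kernel of the differential of a log smooth morphism to a model of $S$. Next apply the induction hypothesis to $gf$. The chain on $X$ is $\cF$-invariant, hence $\cG$-invariant, and afterwards $\cF$ is a subbundle. In both cases we discard the chain on $S$.

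We now make $\cG$ a subbundle. Give $P=X\times{\bf P}^1$ the divisor $D_X\times{\bf P}^1$ and the foliation $\cF\oplus 0$. Let $\Gamma\subset P$ be the graph of $wf$. Then $D_P+\Gamma$ is SNC, and $\Gamma\cong X$ as a pair. Apply Theorem \ref{fol} to $\cI_\Gamma$, obtaining models $P_i$ with centers $Z_i$.

Suppose that the transform of $\cI_\Gamma$ on $P_i$ is the ideal of the strict transform $\Gamma_i$, and that $D_{P_i}+\Gamma_i$ is SNC. We have $Z_i\subset\Gamma_i$. The equation of $\Gamma_i$ and the equations of the members of $D_{P_i}$ which contain $Z_i$ are part of a minimal set of local generators of $\cI_{Z_i}$. The equations of the other members are independent on $Z_i$. So $Z_i$ is a possible center for $D_{P_i}+\Gamma_i$. If $Z_i\ne\Gamma_i$, it follows that $\Gamma_{i+1}\rightarrow\Gamma_i$ is the blow up of a possible center, and that our assumptions hold on $P_{i+1}$.

Since $\cI_\Gamma$ is eventually resolved, we have $Z_i=\Gamma_i$ for some $i$. Then $\Gamma_i$ is an aligned hypersurface. The foliation is not tangent to it on any open set, because $w$ is transcendental over ${\bf C}(S)$. Hence $\Gamma_i$ is transversal. The foliation induced on $\Gamma_i$ annihilates $s_1,\ldots,s_{m-1},w$ and has rank $\dim X-m$, so it is $\cG$. If $\xi\in\cG$, then $(\xi,0)$ lies in $\cF\oplus0$ and preserves $\cI_\Gamma$. Thus the chain $\Gamma_i\rightarrow X$ is $\cG$-invariant.

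Replace $X$ by $\Gamma_i$, and apply the induction hypothesis to $gf$ once more. The chain on $X$ is $\cG$-invariant, so $\cG$ remains a subbundle, and $\cF$ becomes a subbundle again.

It remains to deal with $R$. Locally on $Y$ there is a closed form $\alpha\in\Omega_Y$ which does not vanish on $\cL$. The ideal $\cI_R$ of $R$ consists of the functions $\langle f^*\alpha,\eta\rangle$ with $\eta\in\cF$. For $\xi\in\cG$,
$$
\xi\langle f^*\alpha,\eta\rangle=\eta\langle f^*\alpha,\xi\rangle+\langle f^*\alpha,[\xi,\eta]\rangle=\langle f^*\alpha,[\xi,\eta]\rangle,
$$
so $\cG$ preserves $\cI_R$. Apply Theorem \ref{fol} to $\cF$ and $\cI_R$. The chain is aligned with $\cF$ and is $\cG$-invariant, so both sheaves remain subbundles. The new divisor $R$ lies over the old one, whose preimage is contained in the new divisor $D_X$.
\end{proof}

The next lemma shows that a prepared morphism can follow an aligned blow up of $Y$ without creating new zeros of $df$.

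\begin{Lemma}\label{follow}
Suppose that $f$ is prepared, and that $Y'\rightarrow Y$ is the blow up of a center $C\ne Y$ aligned with $\cL$. Then there is a $\cG$-invariant chain $\pi:X'\rightarrow X$ such that $f$ lifts to a prepared morphism $f':X'\rightarrow Y'$ with the following property. If $p\in\operatorname{Supp}R'$, then $\pi(p)\in\operatorname{Supp}R$, and $\cF'/\cG'\rightarrow\pi^*(\cF/\cG)$ is an isomorphism at $p$.
\end{Lemma}

\begin{proof}
Let $\cJ=\cI_C\cO_X$. Let $X^*\rightarrow X$ be the standard resolution of $\cF(\cJ)$, and let $X'\rightarrow X^*$ be the standard resolution of the transform $\cJ^*$ of $\cJ$. The composite resolves $\cJ$, so $f'$ is a morphism of pairs. Both chains are $\cG$-invariant, by Lemma \ref{flows}. Nothing is changed away from $f^{-1}(C)$. Near a point of $C$, the integer $k$ of Definition \ref{aligned} is 0 or 1.

Suppose that $k=0$. Then $\cL$ preserves $\cI_C$, so $\cF(\cJ)=\cJ$, and the second chain is empty. The bundles $\cF'$, $\cG'$ and $\cL'$ are the pull backs of $\cF$, $\cG$ and $\cL$, and $R'=\pi^*R$.

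Suppose that $k=1$. In suitable coordinates, $\cL$ is generated by $\partial/\partial y$ and $\cI_C=(y,t_1,\ldots,t_l)$. By Lemma \ref{transform}, $\cL'$ is generated by $e\,\partial/\partial y$, where $e$ generates $\cI_C\cO_{Y'}$. Let $\partial\in\cF$ generate $\cF/\cG$. Then
$$
df(\partial)=\rho\,\partial/\partial y,
$$
where $\rho$ is a monomial defining $R$. Thus $\cF(\cJ)=(y,t_1,\ldots,t_l,\rho)$, and $\cF$ preserves this ideal. Hence $X^*\rightarrow X$ is $\cF$-invariant, and $\partial$ still generates $\cF/\cG$ on $X^*$.

Let $q\in X^*$, and let $\mu$ be a monomial generating $\cF(\cJ)\cO_{X^*}$ at $q$. If $q\notin V(\cJ^*)$, then $X'=X^*$ near $q$, and $e/\mu$ is a unit. So $R'$ is defined by the monomial $\rho/\mu$, and the conclusions hold at $q$.

If $q\in V(\cJ^*)$, then $y/\mu$ and all $t_i/\mu$ vanish at $q$, so $\rho/\mu$ is a unit. Let $p\in X'$ lie above $q$, and let $\nu$ generate $\cJ^*\cO_{X'}$ at $p$. Then $e/\mu\nu$ is a unit. The fields in $\cJ^*\partial$ preserve $\cJ^*$, so they lift to $X'$, and $\nu\partial$ is a section of $T_{X'}$. Its image
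$$
df'(\nu\partial)=\nu\rho\,\partial/\partial y
$$
generates $f'^*\cL'$. It follows that $\nu\partial$ is independent of the subbundle $\cG'$ at $p$. So $\cF'=\cG'\oplus\cO_{X'}\nu\partial$ is a subbundle, and $R'=0$ near $p$.
\end{proof}

We will use the weak toroidalization theorem (\cite{AK}, and Theorem 1.1 of \cite{ADK}). Suppose that $f:X\rightarrow Y$ is a dominant morphism of projective varieties, and that $Z\subset X$ is a proper closed subset. The theorem provides projective pairs $\overline X$ and $\overline Y$ with birational morphisms to $X$ and $Y$, such that $f$ lifts to a toroidal morphism of pairs $\overline f:\overline X\rightarrow\overline Y$, and the preimage of $Z$ is contained in $D_{\overline X}$. These birational morphisms need not be chains.

\begin{Lemma}\label{killR}
After a permitted modification, $f$ is prepared and $R=0$.
\end{Lemma}

\begin{proof}
By Lemma \ref{prepare} we may assume that $f$ is prepared. Take $\overline f$ as above, with $Z=D_X$. The morphism $\overline Y\rightarrow Y$ is the blow up of an ideal. Multiply this ideal by the ideal of the image of $D_{\overline Y}$, and apply Theorem \ref{fol} to the product and the foliation $\cL$. We obtain a chain of aligned centers $Y'\rightarrow Y$, with a morphism of pairs $Y'\rightarrow\overline Y$. Applying Lemma \ref{follow} to each center, we obtain a prepared morphism $f':X'\rightarrow Y'$, with $\pi:X'\rightarrow X$.

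Suppose that there is a point $p\in\operatorname{Supp}R'$. By Lemma \ref{follow}, its image at every stage lies in the support of $R$, and $\cF'/\cG'\rightarrow\pi^*(\cF/\cG)$ is an isomorphism at $p$. Let $\partial'\in\cF'$ generate $\cF'/\cG'$ at $p$. Choose a section $\alpha$ of $\Omega_X$ near $\pi(p)$ which annihilates $\cG$ and does not vanish on $\cF/\cG$. Then $\langle\alpha,\partial'\rangle$ is a unit at $p$.

Since $\overline X\rightarrow X$ is a morphism of pairs, $\alpha$ pulls back to a section of $\Omega_{\overline X}$. Generically it lies in $\overline f^*\Omega_{\overline Y}$. This is a subbundle of $\Omega_{\overline X}$, because $\overline f$ is log smooth. So $\alpha$ is a section of $\overline f^*\Omega_{\overline Y}$.

Let $W$ be a nonsingular projective model dominating $X'$ and $\overline X$, and let $q\in W$ lie above $p$. Since $\Omega_{\overline Y}$ pulls back into $\Omega_{Y'}$, we can write $\alpha=\sum a_i\beta_i$, where $a_i\in\cO_{W,q}$ and the $\beta_i$ are sections of $\Omega_{Y'}$. Then some $\langle\beta_i,df'(\partial')\rangle$ is a unit at $p$. This contradicts $p\in\operatorname{Supp}R'$.
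\end{proof}

\section{Toroidalization}

\begin{proof}[Proof of Theorem \ref{tor}]
By Lemma \ref{killR}, we may assume that $\cF$ and $\cL$ are subbundles and that
\begin{equation}\label{surj}
df:\cF\rightarrow f^*\cL\quad\text{is surjective.}
\end{equation}
These conditions are preserved when we apply an $\cL$-invariant chain to $Y$ and an $\cF$-invariant chain to $X$, since both bundles are then replaced by their pull backs. All chains on $Y$ and $X$ in the rest of the proof are of these kinds. In particular, they give permitted modifications.

Apply the induction hypothesis to $g$. We obtain an $\cL$-invariant chain on $Y$, after which there is a log smooth morphism $Y\rightarrow S_1$ to a model of $S$. The induced chain on $X$ is $\cF$-invariant by Lemma \ref{induced}. Now apply the induction hypothesis to $X\rightarrow S_1$. We obtain a chain $S_2\rightarrow S_1$ and an $\cF$-invariant chain on $X$, after which $X\rightarrow S_2$ is log smooth.

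Apply Lemma \ref{lifting} to the centers of $S_2\rightarrow S_1$ in turn. We obtain an $\cL$-invariant chain on $Y$, after which $Y\rightarrow S_2$ is log smooth. The induced chain on $X$ is $T_X$-invariant. It replaces $T_X$ by its pull back, so $X\rightarrow S_2$ remains log smooth.

Both $T_X/\cF$ and $f^*(T_Y/\cL)$ are now identified with the pull back of $T_{S_2}$, compatibly with $df$. Together with (\ref{surj}), this shows that $df$ is surjective.
\end{proof}

\section{Farey subdivisions}\label{SectionFarey}

Throughout this section, $B$ is a projective pair. We identify prime divisors on different models of $B$ when they define the same valuation. For a prime divisor $E$ over $B$, let $A(E)$ be its log discrepancy with respect to $(B,D_B)$. This is a nonnegative integer. Define the {\it height} of $E$ by
$$
h(E)=\operatorname{ord}_E(D_B).
$$
A {\it stratum} of a pair is an irreducible component of an intersection of components of its divisor. We use the standard fact that the center of a divisor of log discrepancy zero on a pair is a stratum (Section 2.3 of \cite{KM}). In particular, $A(E)=0$ implies $h(E)\ge1$.

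Suppose that $\pi:V\rightarrow B$ is a log smooth birational morphism of projective pairs. Then $d\pi$ is an isomorphism, so
$$
K_V+D_V=\pi^*(K_B+D_B).
$$
Thus the log discrepancies of the two pairs agree, and the components of $D_V$ are the prime divisors $E$ of $V$ with $A(E)=0$. It follows that $D_V=\pi^{-1}(D_B)$. There are no exceptional divisors over $B-D_B$, so $\pi$ is an isomorphism over this open set.

\begin{Lemma}\label{farey}
Suppose that $r$ is a positive integer which is at least the height of every component of $D_V$. Then there is a chain $V_r\rightarrow V$ of blow ups of strata of codimension 2 such that the components of $D_{V_r}$ are exactly the prime divisors $E$ over $B$ with
$$
A(E)=0\quad\text{and}\quad h(E)\le r.
$$
\end{Lemma}

\begin{proof}
Give a stratum of codimension 2, contained in the components $E_1$ and $E_2$ of the divisor, the weight $h(E_1)+h(E_2)$. As long as the least weight $s$ is at most $r$, blow up one stratum of weight $s$. The morphism to $B$ remains log smooth, and the exceptional divisor has height $s$. The new strata of codimension 2 lie in the exceptional divisor, so their weights exceed $s$. The number of strata of weight $s$ therefore drops by one, and the process stops after finitely many steps.

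Let $V_r$ be the result. All components of $D_{V_r}$ have height at most $r$, and all weights exceed $r$. Suppose that $A(E)=0$ and that $E$ is not a divisor on $V_r$. Then the center of $E$ is a stratum of codimension at least 2, so it lies in two components $E_1$ and $E_2$ of $D_{V_r}$. Hence
$$
h(E)\ge h(E_1)\operatorname{ord}_E(E_1)+h(E_2)\operatorname{ord}_E(E_2)\ge h(E_1)+h(E_2)>r.
$$
\end{proof}

The point of the lemma is that the set of prime divisors of $V_r$ depends only on $B$ and $r$.

\begin{Lemma}\label{flips}
Suppose that $V\rightarrow B$ and $V'\rightarrow B$ are log smooth birational morphisms of projective pairs, and that $r$ satisfies the hypothesis of Lemma \ref{farey} for both. Then $V_r\dashrightarrow V'_r$ is an isomorphism in codimension one. It is a product of flips over $B$ between projective ${\bf Q}$-factorial varieties with terminal singularities.
\end{Lemma}

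\begin{proof}
By Lemma \ref{farey}, the two varieties have the same prime divisors. This is the first assertion.

Let $\pi:V_r\rightarrow B$ be the structure morphism. Choose a rational number $0<c<1/r$, and set $\Theta=D_{V_r}-c\,\pi^*D_B$. The coefficients of $\Theta$ lie strictly between 0 and 1, and $K_{V_r}+\Theta$ is numerically trivial over $B$. Let $H'$ be an effective very ample divisor on $V'_r$, and let $H$ be its strict transform on $V_r$. For small rational $\epsilon>0$, the pair $(V_r,\Theta+\epsilon H)$ is Kawamata log terminal. Its boundary is big over $B$, since $\pi$ is birational.

By Corollary 1.4.2 of \cite{BCHM}, a minimal model program with scaling for such a pair over $B$ exists and terminates. Each of its steps contracts a ray which is negative on the transform of $H$. The linear system of this transform has no fixed divisor, so no step is divisorial. After finitely many flips we reach a projective ${\bf Q}$-factorial variety $U$ on which the transform $H_U$ is nef over $B$.

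On a common resolution of $U$ and $V'_r$, the difference of the pull backs of $H_U$ and $H'$ is exceptional over both varieties. The negativity lemma (Lemma 3.39 of \cite{KM}), applied in both directions, shows that this difference is zero. Since $H'$ is ample, $U\dashrightarrow V'_r$ is a morphism. It contracts no divisor and its target is nonsingular, so it is an isomorphism.

Finally, let $W$ be any of the varieties in this sequence, and let $D_W$ be the strict transform of $D_{V_r}$. The divisor $K_W+D_W$ is the pull back of $K_B+D_B$. The pull back of $D_B$ has support $D_W$ and is at most $rD_W$. Further, $W-D_W\cong B-D_B$ is nonsingular.

Let $E$ be an exceptional divisor over $W$ whose center lies in $D_W$. Its log discrepancy with respect to $W$, with zero boundary, is
$$
A(E)+\operatorname{ord}_E(D_W).
$$
If $A(E)\ge1$, this exceeds 1 because $\operatorname{ord}_E(D_W)>0$. If $A(E)=0$, then $h(E)>r$ since $E$ is not a divisor on $W$, and so $\operatorname{ord}_E(D_W)\ge h(E)/r>1$. Thus $W$ is terminal.
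\end{proof}

One might hope that $V_r$ and $V'_r$ are isomorphic when $r$ is large. We show that for toric varieties and a general real height this is false. The result is not used in the proof of Theorem \ref{main}.

Let $h$ be a linear form on ${\bf R}^n$ which is injective on ${\bf Z}^n$. Let $\Sigma$ be a nonsingular fan whose primitive generators $a$ satisfy $0<h(a)\le r$. As long as there is a two dimensional cone $\langle a,b\rangle$ with $h(a+b)\le r$, star subdivide the one for which $h(a+b)$ is least. Call the result $\Sigma_r$. As in Lemma \ref{farey}, its rays are generated by all the primitive vectors of the support with $h\le r$. The construction commutes with restriction to a cone, and $(\Sigma_r)_{r'}=\Sigma_{r'}$ for $r'\ge r$.

\begin{Proposition}\label{nosync}
Suppose that $n\ge3$. For almost every $h$, there are two nonsingular fans $\Sigma$ and $\Sigma'$ with the same support, with $h$ positive on their rays, such that $\Sigma_r\ne\Sigma'_r$ for every $r$ for which both are defined.
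\end{Proposition}

\begin{proof}
We use the usual argument for the non-amenability of a lattice action \cite{Z}. Let $G=SL_n({\bf R})$ and $\Lambda=SL_n({\bf Z})$. The group $G$ acts transitively on the space $M$ of all $(x,h)$ with $h(x)=1$. The stabilizer of a point $\omega_0=(x_0,h_0)$ is $SL(\ker h_0)$.

We ignore the null set of $(x,h)$ for which $h$ is not injective on ${\bf Z}^n$, or $x$ lies on a rational hyperplane. For a nonsingular cone $\sigma$ which contains $x$ and has $h$ positive on its rays, let $\sigma_r(x,h)$ be the maximal cone of $\sigma_r$ containing $x$. Let $Q\subset M$ be the set of $(x,h)$ such that any two such cones $\sigma$ and $\tau$ satisfy $\sigma_r(x,h)=\tau_r(x,h)$ for all large $r$. The set $Q$ is measurable and $\Lambda$-invariant. We claim that it has measure zero.

For $\omega=(x,h)\in Q$, let $\sigma$ be the first such cone in a fixed enumeration, and let $a_1,\ldots,a_n$ generate $\sigma_r(x,h)$. Let $m_r(\omega)$ be the uniform probability measure on the lines spanned by the vectors $a_i/h(a_i)-a_j/h(a_j)$ with $i<j$. It is supported on ${\bf P}(\ker h)\subset{\bf P}({\bf R}^n)$. Set $m_r(\omega)=0$ if $\omega\notin Q$, or if $\sigma_r$ is undefined.

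For $\gamma\in\Lambda$ and each $\omega$, we have $\gamma_*m_r(\omega)=m_r(\gamma\omega)$ when $r$ is large. Let $m$ be a weak-$*$ limit of a subsequence of the $m_r$ in the dual of $L^1(M,C({\bf P}({\bf R}^n)))$. Then $m$ is $\Lambda$-equivariant. For almost every $\omega\in Q$, $m(\omega)$ is a probability measure on ${\bf P}(\ker h)$. The integral
$$
\int_{\Lambda\backslash G}(g^{-1})_*\,m(g\omega_0)\,dg
$$
is a finite measure on ${\bf P}(\ker h_0)$ which is invariant under $SL(\ker h_0)$. It is nonzero if $Q$ has positive measure. Since $\dim\ker h_0\ge2$, no such nonzero measure exists. This proves the claim.

Hence for almost every $h$ there are $x$, $\sigma$ and $\tau$ with $\sigma_r(x,h)\ne\tau_r(x,h)$ for arbitrarily large $r$. Let $\Sigma$ and $\Sigma'$ be nonsingular subdivisions of the cone $\sigma+\tau$ which contain $\sigma$ and $\tau$ respectively. If $\Sigma_r=\Sigma'_r$ held for one $r$, it would hold for all larger $r$, which is impossible.
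\end{proof}

\section{Factorization}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X^1,\ldots,X^s$ be nonsingular projective models of the same function field, each with the empty divisor. We first construct chains $V^i\rightarrow X^i$ for which the birational maps
$$
V^1\rightarrow V^2\rightarrow\cdots\rightarrow V^s
$$
are log smooth morphisms of pairs.

This is trivial for $s=1$. Suppose that $V^1,\ldots,V^{s-1}$ have been constructed. By Theorem \ref{standard}, a chain on $V^{s-1}$ makes $V^{s-1}\dashrightarrow X^s$ a morphism. By Theorem \ref{tor}, a further chain on $V^{s-1}$ and a chain $V^s\rightarrow X^s$ make it log smooth. Replace $V^{s-2},\ldots,V^1$ in turn by the results of the induced chains. By 1 of Lemma \ref{lifting}, the morphisms between them remain log smooth.

Now let $B=V^s$, and choose a positive integer $r$ which is at least the height of every component of every $D_{V^i}$. Let $V^i_r\rightarrow V^i$ be the chains of Lemma \ref{farey}. Each $V^i_r\rightarrow X^i$ is a product of blow ups of nonsingular subvarieties. To see this, blow up the components of each center one at a time, and omit those of codimension one. By Lemma \ref{flips}, every map $V^i_r\dashrightarrow V^j_r$ satisfies 2 and 3 of the theorem. The case $s=2$ gives the diagram (\ref{diagram}).
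\end{proof}

\section{List of technical terms}

\noindent
admissible chain, chain, invariant chain: Section \ref{SectionNotation}

\noindent
aligned center: Definition \ref{aligned}

\noindent
canonical rule, datum: Definition \ref{canonical}

\noindent
flip: after Theorem \ref{main}

\noindent
foliation, transversal hypersurface: before Definition \ref{aligned}

\noindent
height, stratum: Section \ref{SectionFarey}

\noindent
induced chain: before Lemma \ref{induced}

\noindent
log smooth, monomial, pair, possible center: Section \ref{SectionNotation}

\noindent
permitted modification: Section \ref{SectionPrepared}

\noindent
prepared morphism: Definition \ref{prepared}

\noindent
standard resolution: after Theorem \ref{standard}

\noindent
transform of an ideal: Section \ref{SectionNotation}

\end{document}
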